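\documentclass[11pt]{amsart}
\usepackage[left=2.3cm,right=2.3cm,top=2.3cm,bottom=2.5cm,a4paper]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Mb}{\overline M}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rank}{rank}

\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
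\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}

\title[Cubic and Gushel--Mukai fourfolds in all genera]
{Gromov--Witten classes of cubic and Gushel--Mukai fourfolds in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a closed formula for the Gromov--Witten classes of smooth cubic fourfolds and Gushel--Mukai fourfolds, in every genus and degree and with arbitrary insertions. Their quantum cohomology is nowhere semisimple. Nevertheless the Givental--Teleman graph sum remains valid, once one term is added to the recursion for the $R$-matrix. In particular the small quantum cohomology ring determines the theory in all genera.

The formula comes from a general result on varieties with a $\CC^*$-action, proved by Galois conjugation in the equivariant parameter.
\end{abstract}

\maketitle

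\section*{Introduction}
In genus $0$, the virtual cycle of stable maps to a hypersurface $X\subset\PP^n$ is an Euler class on the space of maps to $\PP^n$ \cite{KKP}. This quantum Lefschetz property breaks down in higher genus. One would like a substitute that still expresses the invariants of $X$ by data computable on $\PP^n$.

One approach separates a reduced cycle, which is an Euler class, from contributions of lower genus. This was done in genus $1$ by Li--Zinger \cite{LZ}, and for genus $2$ quasimaps by Lee--Li--Oh \cite{LLO}, whose paper is our starting point. Reduced cycles in all genera are defined in \cite{CMMP}. A second approach applies localisation to larger moduli spaces \cite{CGL,GJR,FL}. A third uses degeneration. It gives algorithms \cite{MP,ABPZ} and shows that the Gromov--Witten classes of complete intersections are tautological \cite{ABPZ,MR}.

The model for a \emph{closed} answer is the formula of Givental and Teleman \cite{Gi,Te}, which writes all Gromov--Witten classes as a sum over stable graphs of genus $0$ data. It requires semisimple quantum cohomology, and this fails whenever $h^{p,q}\neq0$ for some $p\ne q$ \cite{HMT}. For Fano complete intersections, Hu has studied genus $0$ and genus $1$ \cite{Hu1,Hu2}; see also \cite{GZZ}. Virasoro constraints in all genera have been announced in \cite{OAI,LiuW}. We do not use them.

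\smallskip
In this paper we obtain a closed formula for two non-semisimple families. Let $X$ be a smooth cubic fourfold, or a Gushel--Mukai fourfold, that is, a smooth section of $\mathrm{Gr}(2,5)$ by a hyperplane and a quadric. Let $\kk$ be an algebraic closure of $\CC(q)$. Put $H=H^*(X,\kk)$, with Poincar\'e pairing $\eta$ and small quantum product $\star$. The Gromov--Witten classes are
\[
\Omega_{g,n}(x_1,\dots,x_n)=\sum_d q^d\,\mathrm{st}_*\Big(\prod_i\ev_i^*x_i\cap[\Mb_{g,n}(X,d)]^{\mathrm{vir}}\Big)\ \in\ H^*(\Mb_{g,n},\kk).
\]
Their degree $0$ part is $\omega_{g,n}(x_1,\dots,x_n)=\eta(x_1\star\dots\star x_n,\Delta^{\star g})$, where $\Delta=\sum\phi_a\star\phi^a$ for dual bases of $H$.

Let $V\subset H^4(X,\kk)$ be the vanishing cohomology, of rank $22$. By Lemma \ref{ring}, the algebra $(H,\star)$ is the product of $3$ (for the cubic) or $4$ copies of $\kk$ and a local algebra
\[
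\kk e_0\oplus V\oplus\kk p,\qquad v\star v'=\eta(v,v')\,p,\quad p\star v=p\star p=0,
\]
with unit $e_0$. This is the cohomology algebra of a K3 surface. Put $e=e_0-\frac12\eta(e_0,e_0)p$. We use three operators on $H$:
\begin{itemize}
\item $U=c_1(X)\star{}$;
\item $\mu$, which is multiplication by $j-2$ on $H^{2j}(X)$;
\item $\nu$, given by $\nu(p)=p$, $\nu(e)=-e$, and $\nu=0$ on $\langle e,p\rangle^\perp$.
\end{itemize}

\begin{Thm}\label{main}
There is a unique $O(V)$-equivariant series $R(z)=1+R_1z+R_2z^2+\cdots\in\End(H)[[z]]$ with $R(z)R(-z)^*=1$ and
\begin{equation}\label{rec}
[R_{k+1},U]\ =\ (k+\mu)R_k-R_k\,\nu,\qquad k\ge0 .
\end{equation}
Put $L=R^{-1}$ and $T(z)=z(1-L(z)1)$. For all stable $(g,n)$ and all $x_i\in H$ we have
\begin{equation}\label{formula}
\Omega_{g,n}(x_1,\dots,x_n)=\sum_{\Gamma}\frac{1}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Bigg[\prod_{\text{vertices}}(T\omega)_{g_v,n_v}\ \prod_{\text{legs}}L(\psi_i)x_i\ \prod_{\text{edges}}\frac{1-L(\psi)L(\psi')^*}{\psi+\psi'}\Bigg].
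\end{equation}
\end{Thm}

The sum is over stable graphs of genus $g$ with $n$ legs, and $\xi_\Gamma$ is the gluing map. The legs and edges are the inputs of the vertex classes, an edge operator being read as a bivector through $\eta$. The translation $T\omega$ is the polynomial in $\kappa$ classes defined by \eqref{transl}.

Without the term $R_k\nu$, the recursion \eqref{rec} is the usual one for semisimple theories. The component of $\Delta$ in the local factor is $24p$, whose square is zero. So only vertices of genus $0$ and $1$ see that factor. For the cubic, with hyperplane class $h$, the operator $U=3h\star{}$ is given by
\begin{equation}\label{cubic}
h\star h=h^2,\quad h\star h^2=h^3+6q,\quad h\star h^3=h^4+15qh,\quad h\star h^4=6qh^2,\quad h\star V=0;
\end{equation}
see \cite{Be}. The numbers $6,15,6$ are counts of lines computed by genus $0$ quantum Lefschetz. No further enumerative input is needed in any genus.

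\smallskip
We deduce Theorem \ref{main} from a general result. Call a variety \emph{elementary} if, at a generic point of its phase space, its Gromov--Witten theory is obtained by Givental's action from a sum of topological theories whose algebras are those of points and K3 surfaces. The precise meaning is in Definition \ref{elem}.

\begin{Thm}\label{transfer}
Let $W$ be a smooth projective variety without odd cohomology, with a $\CC^*$-action. Suppose that a fixed component $F_0$ is a divisor whose normal bundle has weight $\pm1$. If all the other fixed components are elementary, then so is $F_0$.
\end{Thm}

It follows that blowing up or down along an elementary centre preserves the property of being elementary. Both families in Theorem \ref{main} contain rational fourfolds reached by such steps, and deformation invariance covers the other members.

The genus $0$ counterpart of this step is Iritani's decomposition theorem for blowups \cite{Ir2}, on which the theory of atoms \cite{KKPY} rests. We take from \cite{Ir2} the idea of using the deformation to the normal cone together with shift operators. Our localisation argument follows Givental \cite{Gi} and Coates--Givental--Tseng \cite{CGT}. Higher genus blowup formulae under positivity hypotheses are in \cite{LY}.

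We do not solve the higher genus problem for general complete intersections. In particular our results say nothing new about Calabi--Yau $3$-folds.

\subsection*{Notation}
All varieties are smooth and projective over $\CC$ and have no odd cohomology. The degree of a cohomology class is half its topological degree. A star on an operator denotes the adjoint for $\eta$. Outside Theorem \ref{main} we only consider $n\geq1$. The case $n=0$ of \eqref{formula} follows from the case $n=1$, $x_1=1$, because both sides are then pulled back from $\Mb_g$.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Cohomological field theories and the plan}

\subsection*{Theories and equivalences}
Let $\cO$ be a $\CC$-algebra, and $H$ a free $\cO$-module of finite rank with a unimodular symmetric form $\eta$. A \emph{theory} $\Theta$ on $H$ is a collection of $S_n$-equivariant maps
\[
\Theta_{g,n}:H^{\otimes n}\to H^{\mathrm{even}}(\Mb_{g,n})\otimes\cO
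\]
satisfying the two gluing axioms of a cohomological field theory. We assume that the product $\star$ defined by $\Theta_{0,3}$ has a unit. We do not assume that the unit is \emph{flat}, meaning compatible with the forgetful maps. A theory is \emph{topological} if it has degree $0$, and it is then determined by its Frobenius algebra. The degree $0$ part of any theory is a topological theory.

We recall Givental's action from \cite[Section 2]{PPZ}. The translation by $T\in z^2H[[z]]$ is
\begin{equation}\label{transl}
(T\Theta)_{g,n}(x_1,\dots,x_n)=\sum_{m\geq0}\frac1{m!}\,\pi_{m*}\Theta_{g,n+m}\big(x_1,\dots,x_n,T(\psi_{n+1}),\dots,T(\psi_{n+m})\big),
\end{equation}
where $\pi_m$ forgets the last $m$ points. An invertible series $L\in\Hom(H',H)[[z]]$ is \emph{symplectic} if $L(z)L(-z)^*=1$. For such $L$, let $L\cdot\Theta$ be the theory on $H'$ given by the graph sum \eqref{formula} with $\Theta$ at the vertices. Translations compose additively, and
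\begin{equation}\label{rules}
L'\cdot(L\cdot\Theta)=(LL')\cdot\Theta,\qquad T(L\cdot\Theta)=L\cdot\big((LT)\Theta\big).
\end{equation}
We call $\Theta$ and $L\cdot(T\Theta)$ \emph{equivalent}. Then $L(0)$ is an isomorphism of their Frobenius algebras.

If $\cO$ is complete along an ideal $\fm$, formula \eqref{transl} also makes sense for $T=sz$ with $s\in\fm H$, and \eqref{rules} still holds. We do not count this as an equivalence. It changes the product to $x\star y\star(1-s)^{-1}$, which gives an isomorphic algebra with unit $1-s$. It takes topological theories to topological theories.

A \emph{rescaling} multiplies $\Theta_{g,n}$ by $a^{2-2g-n}$ for some $a\in\cO^\times$. The exponent is additive over the vertices of a graph. So rescaling preserves the property of being equivalent to a topological theory.

\subsection*{Elementary varieties}
For a variety $Y$, let $\Omega^Y$ be its Gromov--Witten theory, with a Novikov variable $Q^\beta$ for each effective $\beta\in H_2(Y,\ZZ)/\mathrm{torsion}$. Let $\Omega^Y_\tau$ be its shift by $\tau$, defined by \eqref{transl} with $T$ replaced by the constant $\tau$. Put
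\[
\Omega^Y(\tau,s):=(sz)\,\Omega^Y_\tau,\qquad \tau\in H^{\geq4}(Y),\quad s\in H^{\geq2}(Y).
\]
Each insertion of $\tau$ or $s\psi$ raises the degree of the resulting class. So this theory is defined over the domain $\Lambda_Y:=\CC[\tau,s][[Q]]$. The omitted components of $\tau$ and $s$ are governed by the unit, divisor and dilaton equations.

\begin{defi}\label{elem}
A theory over an algebraically closed field $K$ is \emph{elementary} if it is equivalent to a topological theory, and each local factor of its algebra is isomorphic to $K$ or to the cohomology algebra of a K3 surface. A variety $Y$ is \emph{elementary} if $\Omega^Y(\tau,s)$ is elementary over an algebraic closure of $\Frac\Lambda_Y$.
\end{defi}

By Lemma \ref{descent} below, one may use any algebraically closed field containing the coefficients of the theory.

\begin{lemm}\label{base}
K3 surfaces, and varieties with semisimple small quantum cohomology, are elementary.
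\end{lemm}
\begin{proof}
For a K3 surface $S$, the classes with $\beta\neq0$ vanish. For $\beta=0$ the virtual class is the Euler class of $\mathbb E^\vee\boxtimes T_S$, with $\mathbb E$ the Hodge bundle. It is $c_2(S)$ in genus $1$, and it vanishes for $g\ge2$ by Mumford's relation. So $\Omega^S_\tau=\Omega^S$ is topological, and hence so is $\Omega^S(\tau,s)$.

In the semisimple case, Teleman's theorem \cite{Te} says that $\Omega^Y_\tau$ is equivalent to a topological theory over an algebraically closed field $K_0\supset\CC[\tau][[Q]]$. By \eqref{rules} the same holds for $\Omega^Y(\tau,s)$ over $K_0[[s]]$, which contains $\Lambda_Y$.
\end{proof}

\subsection*{Plan of the proofs}
Section \ref{split} shows that a direct summand of a theory is determined, up to equivalence, by its idempotent. In Section \ref{local} we prove that the equivariant theory of $W$ is equivalent to the sum of the theories of the fixed components. This requires inverting the equivariant parameter $\lambda$, whereas the theory of $W$ is polynomial in $\lambda$ in each curve class. So a Galois group permutes the local factors. In Section \ref{galois} we use the Seidel element to show that each factor coming from $F_0$ is conjugate to a factor coming from another component, and Theorem \ref{transfer} follows. In Section \ref{small} we specialise to $\tau=s=0$ and find $R$ from the dimension axiom.

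\section{Splitting and descent}\label{split}

\subsection{Splitting along an idempotent}
Let $\Theta=\Theta'\oplus\Theta''$ be a direct sum of theories on $H'\oplus H''$, and let $f$ be the unit of $H'$. Suppose that $L=1+rz^k+O(z^{k+1})$ is symplectic, with $k\ge1$. Then for $x\in H'$ and $y\in H''$,
\begin{equation}\label{mixed}
\int_{\Mb_{0,k+3}}(L\cdot\Theta)_{0,k+3}(y,x,f,\dots,f)\ =\ \eta(ry,x).
\end{equation}
Indeed, an edge or a nonconstant leg term raises the degree by at least $k=\dim\Mb_{0,k+3}$. The term with neither vanishes because $\Theta$ is a direct sum. In every other term there is exactly one, and the vertex classes have degree $0$. Such a term vanishes if $y$ itself meets an element of $H'$ at its vertex. By stability this happens unless $r\psi^k$ is applied to the leg $y$. That term gives \eqref{mixed}, since $\int\psi^k=1$.

\begin{lemm}\label{splitting}
Let $\Xi$ be a theory over a local domain $\cO$, contained in a field $K$, and let $f$ be an idempotent of $\Xi$. Suppose that $\Xi$ is equivalent over $K$ to $\Theta'\oplus\Theta''$, with $f$ corresponding to the unit of $\Theta'$. Then $\Xi$ is equivalent over $\cO$ to a sum $\Xi'\oplus\Xi''$, where $\Xi'$ and $\Xi''$ are equivalent over $K$ to $\Theta'$ and $\Theta''$.

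If moreover $\Xi=\Xi_1\oplus\Xi_2$ and $f$ belongs to $\Xi_1$, the equivalence over $\cO$ can be chosen to act on $\Xi_1$ alone.
\end{lemm}
\begin{proof}
Put $H'=f\star H$ and $H''=(1-f)\star H$. Translations preserve direct sums, so we may assume that $\Xi=L\cdot\Theta$, where $\Theta=\Theta'\oplus\Theta''$ and $L(0)=1$.

Suppose $L=1+rz^k+O(z^{k+1})$. Write $r=r_d+r_o$ with $r_d$ block diagonal and $r_o$ off-diagonal. Both $\exp(r_dz^k)$ and $\exp(r_oz^k)$ are symplectic. By \eqref{mixed} and the relation $r_o^*=(-1)^{k+1}r_o$, the operator $r_o$ is defined over $\cO$. Replace
\[
\Theta\ \text{ by }\ \exp(r_dz^k)\cdot\Theta,\qquad \Xi\ \text{ by }\ \exp(-r_oz^k)\cdot\Xi.
\]
The first change acts on $\Theta'$ and $\Theta''$ separately, and the second is an equivalence over $\cO$. The new $L$ is $1+O(z^{k+1})$. Iterating, we obtain $z$-adically convergent products, and in the limit $\Xi=\Theta$.

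If $\Xi=\Xi_1\oplus\Xi_2$ and $f$ belongs to $\Xi_1$, the left side of \eqref{mixed} vanishes for $y$ in the state space of $\Xi_2$. So each $r_o$ acts on the state space of $\Xi_1$ alone.
\end{proof}

Let $\Xi$ be a theory over an algebraically closed field. Call a primitive idempotent $f$ \emph{elementary} if $\Xi$ is equivalent to $\Theta'\oplus\Theta''$, with $\Theta'$ elementary and $f$ corresponding to its unit.

\begin{coro}\label{summand}
Suppose that $\Xi$ is equivalent to $\Xi_1\oplus\Xi_2$. Then $\Xi_1$ is elementary if and only if each of its primitive idempotents is elementary for $\Xi$.
\end{coro}
\begin{proof}
A topological theory is the direct sum of its local factors, which gives one implication. For the other, use Lemma \ref{splitting} to split an elementary local summand off $\Xi_1$. Move it into $\Xi_2$ and apply induction.
\end{proof}

\subsection{Descent}

\begin{lemm}\label{descent}
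Let $K_0\subset\cO\subset K$, with $K_0$ and $K$ fields. Let $\omega$ be a topological theory over $K_0$, and $\Xi$ a theory over $\cO$ with degree $0$ part $\omega$. If $\Xi$ is equivalent to a topological theory over $K$, then $\Xi=L\cdot(T\omega)$ with $L,T$ defined over $\cO$ and $L(0)=1$.

If $K_0=K$ and a reductive group preserves $\Xi$ and $\eta$, then $L$ and $T$ can be chosen invariant.
\end{lemm}
\begin{proof}
The pairs $(L,T)$ with $L(0)=1$ form a pro-unipotent group $G$. Its Lie algebra is $\prod_{k\geq1}\fg_k$, where $\fg_k$ is the finite-dimensional space of infinitesimal pairs $(rz^k,tz^{k+1})$. An element $x\in\fg_k$ acts on $\omega$ by a collection $\rho_k(x)$ of classes of pure degree $k$. The map $\rho_k$ is linear over $K_0$, and $\exp(x)$ fixes $\omega$ if $\rho_k(x)=0$.

By hypothesis $\Xi=\gamma\omega$ with $\gamma\in G(K)$. Suppose that $\Xi$ and $\omega$ agree in degrees less than $k$. If $\log\gamma$ has leading term $x\in\fg_j$ with $j<k$, then $\rho_j(x)=0$, and we replace $\gamma$ by $\gamma\exp(-x)$. So we may assume that $\log\gamma$ starts in $\fg_k$. The degree $k$ part of $\Xi$ then lies in $\mathrm{im}(\rho_k)\otimes K$. Its coefficients lie in $\cO$, so it equals $\rho_k(x')$ for some $x'\in\fg_k\otimes\cO$. Replace $\Xi$ by $\exp(-x')\Xi$ and iterate. For the last assertion, choose $x'$ in an invariant complement of $\ker\rho_k$.
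\end{proof}

\section{Localisation}\label{local}

\subsection{Graph sums with descendants}
Let $(\Lambda,\fm)$ be a complete local $\CC$-algebra. Let $F$ be a possibly disconnected variety, with $Q^\beta$ specialised into $\fm$ for $\beta\neq0$, and tending to $0$ as $\beta$ grows. Twist its virtual classes by invertible multiplicative classes of complexes $R\pi_*\mathsf f^*N$, where $\pi$ is the universal curve, $\mathsf f$ the universal map and $N$ a bundle on $F$. This gives a theory $\Omega^{F,\tw}$ on $H_F=H^*(F)\otimes\Lambda$. For $a(z)\in\fm H_F[[z]]$ and $y_i(z)\in H_F[[z]]$ put
\[
D^a_{g,n}(y_1,\dots,y_n)=\sum_{\beta,m}\frac{Q^\beta}{m!}\,\mathrm{st}_*\Big(\prod_{i\le n}\ev_i^*y_i(\psi_i)\prod_{j>n}\ev_j^*a(\psi_j)\cap[\Mb_{g,n+m}(F,\beta)]^{\tw}\Big).
\]
Here $\mathrm{st}$ is the map to $\Mb_{g,n}$, and the $\psi$ classes are those of the space of maps.

\begin{lemm}\label{resum}
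Let $\Xi$ be a theory on $H$ over $\Lambda$. Suppose that $\Xi$ is a sum over stable graphs with vertices $D^a$, legs $\ell(z)\in\Hom(H,H_F)[[z]]$ and edges $v(z,w)\in\fm H_F^{\otimes2}[[z,w]]$. Suppose also that $\ell$ is, modulo $\fm$, an isomorphism independent of $z$. Then
\[
\Xi=L\cdot(T\,\Omega^{F,\tw}_\tau)
\]
for some $\tau\in\fm H_F$, $T\in z\,\fm H_F[[z]]$ and symplectic $L$.
\end{lemm}
\begin{proof}
We use the comparison of descendants and ancestors \cite{KM}. In the theory shifted by $\tau$, the insertion $y(\psi)$ equals the insertion $[S_\tau y]_+(\bar\psi)$. Here $\bar\psi$ is pulled back from the moduli space of curves, $S_\tau(z)=1+O(z^{-1})$ is the usual series of genus $0$ two-point invariants, and $[\ ]_+$ discards negative powers of $z$. This is an identity of cycles. It follows by splitting the virtual class along the boundary divisor $\psi-\bar\psi$.

By the formal implicit function theorem there is a unique $\tau\in\fm H_F$ for which $T:=[S_\tau(a-\tau)]_+$ vanishes at $z=0$. Write $a=\tau+(a-\tau)$ and apply the comparison. Since $T$ is divisible by $z$, the first $n$ ancestor classes may be replaced by their pullbacks from $\Mb_{g,n}$. So
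\[
D^a_{g,n}(y_1,\dots,y_n)=\Theta_{g,n}\big([S_\tau y_1]_+(\psi_1),\dots,[S_\tau y_n]_+(\psi_n)\big),\qquad\Theta:=T\,\Omega^{F,\tw}_\tau.
\]
Thus $\Xi$ is a graph sum with vertices $\Theta$, legs $L=[S_\tau\ell]_+$, and an edge operator $B(z,w)\equiv0\bmod\fm$.

Restrict this graph sum to a boundary divisor $\Mb_{0,n+1}\times\Mb_{0,n'+1}$. By the excess intersection formula, we obtain two graph sums joined by the operator $1-(\psi+\psi')B(\psi,\psi')$. By the gluing axiom for $\Xi$, they may also be joined by $L(\psi)L(\psi')^*$. Let $C(z,w)$ be the difference of these operators. If $C\ne0$, let $C_0$ be its leading term for the $\fm$-adic filtration. Modulo $\fm$, both graph sums are given by the cup product on $H^*(F)$, which has a unit and a nondegenerate pairing. So $C_0(\psi,\psi')=0$ on $\Mb_{0,n+1}\times\Mb_{0,n'+1}$ for all $n,n'$. This forces $C_0=0$, a contradiction. Hence
\[
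(z+w)B(z,w)=1-L(z)L(w)^*.
\]
So $L$ is symplectic and $\Xi=L\cdot\Theta$.
\end{proof}

\subsection{The equivariant theory}
Let $\CC^*$ act on $W$, with equivariant parameter $\lambda$. Fix an ample divisor $A$ and set $Q^\beta=q^{A\cdot\beta}$. Let $t,u$ be formal elements of $H^*_{\CC^*}(W)$, with coordinates taken in a $\CC[\lambda]$-basis. The translated equivariant theory
\[
\Theta^W:=(uz)\,\Omega^W_t
\]
is defined over $\CC[\lambda][[q,t,u]]$. Put $\Lambda=\CC(\lambda^{1/2})[[q,t,u]]$, with maximal ideal $\fm$.

\begin{prop}\label{loc}
For each fixed component $F$ there is an injective homomorphism $\varphi_F:\Lambda_F\to\Lambda$ such that $\Theta^W$ is equivalent over $\Lambda$ to the direct sum of rescalings of the theories $\varphi_F(\Omega^F(\tau,s))$. Modulo $\fm$, the unit of the summand of $F$ is the classical idempotent of $F$.
\end{prop}
\begin{proof}
\emph{Step 1: virtual localisation.} We apply \cite{GP} to $\Omega^W_{t}$. Consider a fixed stable map $\mathsf f:C\to W$, with $n$ markings and further markings carrying $t$. Let $\bar C$ be the stabilisation of $C$ with its first $n$ markings. A component of $C$ that does not map into the fixed locus is a smooth rational curve with at most two special points. So it is contracted in $\bar C$.

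Call a connected component of $\mathsf f^{-1}(W^{\CC^*})$ a \emph{core} if it contains a component that survives in $\bar C$. The rest of $C$ consists of rational trees of three kinds:
\begin{itemize}
\item \emph{tails}, attached to the cores once, with none of the first $n$ markings;
\item \emph{legs}, attached once, with one of these markings;
\item \emph{edges}, attached twice, with none of them.
\end{itemize}
The cores, edges and $n$ markings form a stable graph.

At an attaching point, the cotangent line has weight zero on the core and nonzero weight on the tree. So these nodes persist throughout each component of the fixed locus. Up to automorphisms, the fixed locus is therefore a disjoint union of fibre products of spaces $\Mb_{g',n'}(F,\beta)$ and spaces of trees. The latter are the open and closed substacks of genus $0$ fixed loci on which the cotangent lines at the attaching points have nonzero weight. This description does not need the orbits to be isolated.

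The localised virtual class splits accordingly. A core contributes its virtual class twisted by $1/e_{\CC^*}(R\pi_*\mathsf f^*N_{F/W})$. An attaching node contributes the diagonal of the twisted pairing and the factor $1/(-\psi_{\mathrm{core}}-\psi_{\mathrm{tree}})$, which we expand in powers of $\psi_{\mathrm{core}}$. Integrating over the trees gives a graph sum as in Lemma \ref{resum}. Every tree has positive degree. So modulo $q$ we have $a=t|_{W^{\CC^*}}$ and $v=0$, and $\ell$ is the restriction map. We obtain
\begin{equation}\label{step1}
\Omega^W_t=L\cdot\bigoplus_F T_F\,\Omega^{F,\tw}_{\tau_F},
\end{equation}
where modulo $q$ we have $\tau_F=t|_F$, $T_F=0$, and $L$ is the restriction map. By the unit and divisor equations, the component of $\tau_F$ in $H^0(F)$ has no effect, and the component $\tau_F^{(2)}\in H^2(F)$ multiplies $Q^\beta$ by $\exp(\beta\cdot\tau^{(2)}_F)$.

\smallskip
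\emph{Step 2: removing the twist.} Let $N_{F/W}=\bigoplus N_w$ be the weight decomposition. The twist is
\[
\prod_w(w\lambda)^{-\rank R\pi_*\mathsf f^*N_w}\cdot\exp\Big(\sum_{w}\sum_{k\geq1}b_{w,k}\ch_k(R\pi_*\mathsf f^*N_w)\Big),\qquad b_{w,k}=\frac{(k-1)!}{(-w\lambda)^k}.
\]
By Riemann--Roch, the first factor multiplies $Q^\beta$ by some $c_\beta\in\CC(\lambda)^\times$. Apart from this it is a rescaling, up to an isometry.

For the second factor, regard the $b_{w,k}$ as formal variables, and write $\Omega^b_\tau$ for the twisted theory. The Grothendieck--Riemann--Roch formula of Coates--Givental \cite{CG} expresses $\ch_k(R\pi_*\mathsf f^*N_w)$, capped with the virtual class, as a sum of three kinds of terms. These are descendant insertions at one extra marking, at an existing marking, and at the two branches of a node. A node which disappears under stabilisation contributes to a tail or a leg. Any other node gives a stable graph with one edge. So Lemma \ref{resum} applies after adjoining a square-zero variable. It shows that the derivative of $\Omega^b_\tau$ in $b$ is a derivative in $\tau$ plus the infinitesimal action of a pair $(L,T)$. We integrate this formal differential equation along the segment from $0$ to $b$, and get
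\begin{equation}\label{step2}
\Omega^b_\tau=L'\cdot(T'\,\Omega^F_{\tau'}),\qquad T'(0)=0,\qquad (L',T',\tau')=(1,0,\tau)\ \text{ at }b=0.
\end{equation}

These constructions are homogeneous, where $\deg Q^\beta=c_1(F)\cdot\beta$, $\deg b_{w,k}=-k$, and the coordinates of $\tau$ in $H^{2j}(F)$ have degree $1-j$. Take $\tau\in H^{\ge4}(F)$, so that all variables except $Q$ have negative degree. Then:
\begin{itemize}
\item the coefficient of each $Q^\beta z^i$ in $L',T',\tau'$ is a polynomial in $b$ and $\tau$, so we may substitute the values of $b_{w,k}$;
\item the $H^2$-component of $\tau'$, and the $H^0$-component of the linear term of $T'$, vanish at $Q=0$;
\item at $Q=0$, the map $\tau\mapsto(\tau')^{\ge4}$ has unipotent Jacobian.
\end{itemize}

\smallskip
\emph{Step 3: the homomorphism $\varphi_F$.} Combine \eqref{step1}, \eqref{step2} and the translation by $uz$, using \eqref{rules}. Up to equivalence and rescaling, the summand of $F$ is the translation of $\Omega^F_{\hat\tau_F}$ by $(s_F^0+s_F)z$, with
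\[
Q^\beta=c_\beta\,q^{A\cdot\beta}e^{\beta\cdot\sigma_F}.
\]
Here $\sigma_F\in H^2(F)\otimes\fm$, $\hat\tau_F\in H^{\ge4}(F)\otimes\Lambda$, $s_F^0\in\fm$ and $s_F\in H^{\ge2}(F)\otimes\Lambda$. By the dilaton equation, this is a rescaling of $\Omega^F(\hat\tau_F,s_F/(1-s^0_F))$. These substitutions define $\varphi_F$.

At $q=0$, the Jacobian of $(\sigma_F,\hat\tau_F)$ with respect to $t$ is surjective, by Steps 1 and 2. The Jacobian of $(s_F^0,s_F)$ with respect to $u$ is surjective because $L(0)$ and $L'(0)$ are invertible. So the coordinates of $\sigma_F,\hat\tau_F,s_F^0,s_F$, minus their constant terms, together with $q$ form part of a coordinate system on $\Lambda$. Only finitely many effective $\beta$ have a given degree, and the functions $e^{\beta\cdot\sigma_F}$ are linearly independent. Hence $\varphi_F$ is injective.

The last assertion follows from Step 1, since the later steps act on each summand separately.
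\end{proof}

\section{Conjugate factors}\label{galois}

\subsection{Proof of Theorem \ref{transfer}}
We use the equivariant Seidel elements of the action and of its inverse \cite[Section 3]{Ir1}; see \cite{Se,MT} for the non-equivariant case. They are classes $S,S'\in H^*_{\CC^*}(W)[[q]]$, defined without inverting $\lambda$, with
\begin{equation}\label{seidel}
S\star S'=q^m\ \text{ for some }m\geq0,\qquad S\equiv\pm[F_0]\mod q .
\end{equation}
The product is the small equivariant quantum product. The first relation is the composition law for shift operators at $z=0$. The second is the contribution of the minimal section class, using that $F_0$ is an extremal fixed component with normal weight $\pm1$.

Put $\cO=\CC[\lambda][[q,t,u]]$, a normal domain, and let $K$ be an algebraic closure of $\Frac\Lambda$. The group $\mathcal G=\Aut(K/\Frac\cO)$ fixes $\Theta^W$. So it permutes the primitive idempotents of $\Theta^W$ over $K$. It takes elementary idempotents to elementary ones, as we see by applying an automorphism to all coefficients of an equivalence.

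We claim that no orbit of $\mathcal G$ is contained in the summand of $F_0$ given by Proposition \ref{loc}. Suppose otherwise, and let $f$ be the sum of such an orbit. It is a nonzero idempotent defined over $\Frac\cO$. Let $P_f(x)$ and $P_{1-f}(x)$ be the characteristic polynomials of multiplication by $S$ on the corresponding factors of $\Theta^W$. Their product lies in $\cO[x]$. By normality, so does each of them.

The polynomial $P_f$ divides the characteristic polynomial of $S$ on the summand of $F_0$. Modulo $\fm$, the class $S$ acts there as $\pm\lambda$ plus a nilpotent operator. Hence
\[
P_f(0)\equiv\pm\lambda^{n}\mod (q,t,u),\qquad n=\deg P_f>0.
\]
Now set $t=u=0$. By \eqref{seidel}, the product $P_f(0)P_{1-f}(0)$ divides a power of $q$ in $\CC[\lambda][[q]]$. The prime $q$ does not divide $P_f(0)$, so $P_f(0)$ is a unit. But $\lambda^n$ is not a unit of $\CC[\lambda]$. This proves the claim.

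Each $\varphi_F$ is injective. So the summand of $F$ is elementary over $K$ exactly when $F$ is elementary. By the claim, every primitive idempotent in the summand of $F_0$ is conjugate to one in another summand, and is therefore elementary. Corollary \ref{summand} shows that the summand of $F_0$ is elementary, and hence so is $F_0$.\qed

\subsection{Fourfolds}
\begin{coro}\label{blowup}
Let $Z\subset Y$ be an elementary subvariety. Then $Y$ is elementary if and only if $\Bl_ZY$ is.
\end{coro}
\begin{proof}
Let $W=\Bl_{Z\times0}(Y\times\PP^1)$, with the action induced by the standard one on $\PP^1$. Its fixed components are $Y$, $Z$ and $\Bl_ZY$. The first and last are divisors with normal weight $\pm1$. Apply Theorem \ref{transfer} to each of them.
\end{proof}

\begin{coro}\label{fourfolds}
Smooth cubic fourfolds and Gushel--Mukai fourfolds are elementary.
\end{coro}
\begin{proof}
By deformation invariance, one member of each family suffices. Let $x,y$ be two triples of coordinates on $\PP^5$, and let $G_{21},G_{12}$ be general forms of bidegrees $(2,1)$ and $(1,2)$. The cubic $X=\{G_{21}+G_{12}=0\}$ is smooth and contains the planes $\{x=0\}$ and $\{y=0\}$. Its blowup along them is the hypersurface $\{w_1G_{21}+w_2G_{12}=0\}$ in a $\PP^1$-bundle over $\PP^2\times\PP^2$. This is also the blowup of $\PP^2\times\PP^2$ along the K3 surface $\{G_{21}=G_{12}=0\}$.

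Next let $X$ be a general Gushel--Mukai fourfold containing a $\sigma$-plane. Its blowup along the plane is the blowup of a smooth quadric fourfold along a surface, which is itself a K3 surface blown up at one point \cite[Section 7.1]{DIM}.

A point, $\PP^2$, $\PP^2\times\PP^2$ and the quadric have semisimple small quantum cohomology. So Lemma \ref{base} and Corollary \ref{blowup} apply.
\end{proof}

\section{The formula on small quantum cohomology}\label{small}
We return to the notation of Theorem \ref{main}. The monodromy group acts on $V$ with Zariski closure $O(V)$. This follows from \cite[Section 4.4]{De}, because the intersection form on $V$ is indefinite. So $\Omega$ is $O(V)$-invariant, where $O(V)$ acts trivially on $V^\perp$.

\subsection{The quantum cohomology ring}
\begin{lemm}\label{ring}
The algebra $(H,\star)$ has the form stated in the Introduction. The operator $U$ has distinct nonzero eigenvalues on the factors $\kk$. On the remaining factor it is a multiple of $p\star{}$.
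\end{lemm}
\begin{proof}
The space $V^\perp$ has dimension $5$ for the cubic and $6$ for the Gushel--Mukai fourfold. We first find $\dim V^\perp-2$ distinct nonzero eigenvalues of $U$. For the cubic, \eqref{cubic} shows that $h\star{}$ has characteristic polynomial $x^2(x^3-27q)$ on $V^\perp$.

For the Gushel--Mukai fourfold, set $q=1$. The regularised quantum period is
\[
\sum_{d\geq0}\binom{2d}{d}^2\Bigg(\sum_{j}\binom dj^2\binom{d+j}j\Bigg)x^{2d},
\]
by quantum Lefschetz; see \cite{CGKS}. Its radius of convergence is $1/(4\phi^{5/2})$, where $\phi=(1+\sqrt5)/2$, and by Pringsheim's theorem this number is a singular point. The nonzero finite singular points of the regularised quantum differential equation are inverses of eigenvalues of $U$. So $4\phi^{5/2}$ is an eigenvalue. Since $U$ is a rational matrix, so are all four roots of its minimal polynomial $x^4-176x^2-256$.

The connected group $SO(V)$ fixes every idempotent. So the irreducible representation $V$ lies in one local factor $A_0$, and in fact in its radical. By equivariance $v\star v'=\eta(v,v')p$, for an invariant element $p$ of the radical with $\eta(p,1)=1$. Hence $\dim(A_0\cap V^\perp)\geq2$. The operator $U$ acts on $V$ by a scalar, which is zero for degree reasons since $X$ has index at least $2$. So the nonzero eigenvalues belong to other factors. Counting dimensions, each of these is $\kk$, and $A_0=\kk e_0\oplus V\oplus\kk p$. The remaining assertions follow from equivariance and the nilpotence of $p$ and of $U|_{A_0}$.
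\end{proof}

\subsection{Specialisation}
For symplectic $L$ with $L(0)=1$, put
\[
\Phi(L):=L\cdot(T_L\,\omega),\qquad T_L:=z(1-L1).
\]
The same formula defines a group action on theories with flat unit \cite[Section 2]{PPZ}. Over the dual numbers we also allow $L(0)$ to be infinitesimally close to $1$.

\begin{prop}\label{special}
We have $\Omega=\Phi(L)$ for some $O(V)$-equivariant symplectic $L\in1+z\End(H)[[z]]$.
\end{prop}
\begin{proof}
Since $X$ is Fano, $\Xi:=\Omega^X(\tau,s)$ is defined over $\cO:=\kk[[\tau,s]]$. It reduces to $\Omega$ modulo the maximal ideal $\fm$. By Corollary \ref{fourfolds}, it is elementary over an algebraic closure $K$ of $\Frac\cO$. The idempotents in Lemma \ref{ring} lift to $\cO$. By Lemma \ref{splitting}, $\Xi$ is equivalent over $\cO$ to the sum of theories of rank $1$ and a theory $\Xi_0$ of rank $24$, each equivalent over $K$ to a topological theory.

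We modify each summand so that its Frobenius algebra is defined over $\kk$, without changing the summand modulo $\fm$. In rank $1$, a rescaling by an element of $1+\fm$ does this.

Let $B$ be the algebra of $\Xi_0$, with unit $e_B$. The algebra $B\otimes K$ is not semisimple, by \cite{HMT} and $h^{3,1}(X)=1$. It has rank $24$ and $\Xi$ is elementary, so it is the algebra of a K3 surface. Let $J\subset B$ be the kernel of $x\mapsto\tr(x\star{})$. Then $B=\cO e_B\oplus J$ and $J\otimes K$ is the radical. So $J$ is an ideal with $J^3=0$. The module $J^\perp\subset J$ has a generator $p_B$ with $\eta(p_B,e_B)=1$. For $v,v'\in\langle e_B,p_B\rangle^\perp$ we have $v\star v'=\eta(v,v')p_B$. All unimodular symmetric forms of a given rank over $\cO$ are isomorphic. So $B$ is determined, as a Frobenius algebra, by $c=\eta(e_B,e_B)\in\cO$.

Translate $\Xi_0$ by $yp_Bz$, where $y=(c-c(0))/2\in\fm$. This replaces the unit by $e_B-yp_B$, and $c$ by the constant $c(0)$. The result is still equivalent over $K$ to a topological theory. Indeed, write $\Xi_0=L_0\cdot(T_0\,\omega_B)$ over $K$, with $L_0(0)=1$. By \eqref{rules} the translation equals, order by order in $y$,
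\[
L_0\cdot\big((T_0+yzL_0p_B)\,\omega_B\big).
\]
For each $(g,n)$ this is a polynomial in $y$, because $p_B\star p_B=0$. So the identity holds for our value of $y$, and exhibits an equivalence with the topological theory $(yp_Bz)\,\omega_B$.

Now apply Lemma \ref{descent} with $K_0=\kk$ to the modified summands, and reduce modulo $\fm$. This shows that $\Omega$ is equivalent to $\omega$. By the last part of that lemma, $\Omega=L\cdot(T\omega)$ with $L$ equivariant and $L(0)=1$.

It remains to show that $T=T_L$. Since $\Omega$ has a flat unit, so does $(T-T_L)\omega$. If $T-T_L$ has leading term $yz^{k+1}$, the degree $k$ part of this theory on $(x,1,\dots,1)$ in $\Mb_{0,k+3}$ is $\eta(x,y)\kappa_k$. It must vanish for all $x$, while $\kappa_k\ne0$. So $y=0$.
\end{proof}

\subsection{The dimension axiom}
\begin{lemm}\label{shift}
Let $x\in H$ and $M=x\star{}$. Then
\[
\pi_{1*}\Phi(L)_{g,n+1}(\dots,x)=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\Phi\Big(L+\varepsilon\frac{[M,L]}z\Big)_{g,n}(\dots).
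\]
\end{lemm}
\begin{proof}
Let $B(z,w)=(1-L(z)L(w)^*)/(z+w)$, and write the extra leg as $x+(Lx-x)$. Suppose first that its vertex remains stable when the leg is forgotten. Then $Lx-x$ is an additional translation. By the string equation, the term $x$ replaces one other input $y(z)$ at that vertex by $M(y(z)-y(0))/z$. Otherwise the vertex is trivalent of genus $0$, and contracting it changes a leg or an edge. So the variations of the translation, the legs and the edges are
\begin{gather*}
\frac{MT_L}z+Lx-x=-[M,L]1,\qquad\quad M\frac{L-1}z+B(z,0)M=\frac{[M,L]}z,\\
M\frac{B(z,w)-B(0,w)}z+\frac{B(z,w)-B(z,0)}wM+B(z,0)MB(0,w).
\end{gather*}
Multiplied by $z+w$, the last expression is
\[
-\frac{[M,L(z)]}z\,L(w)^*-L(z)\frac{[M,L(w)]^*}w .
\]
These are exactly the variations of $T_L$, $L$ and $B$ in the direction $[M,L]/z$.
\end{proof}

Let $\fs$ be the Lie algebra of $O(V)$-equivariant series $r=\sum_{k\geq0}r_kz^k$ with $r_k^*=(-1)^{k+1}r_k$ and $\Phi(1+\varepsilon r)=\omega$, where $\varepsilon^2=0$. Since $\omega$ has degree $0$, each term $r_kz^k$ of an element of $\fs$ lies in $\fs$.

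\begin{lemm}\label{homog}
For any $L$ as in Proposition \ref{special}, the series
\begin{equation}\label{defr}
r:=\Big(z\frac{dL}{dz}-L\mu+\frac{[U,L]}z\Big)L^{-1}
\end{equation}
lies in $\fs$.
\end{lemm}
\begin{proof}
The series $r$ is equivariant and infinitesimally symplectic. Consider the effect on $\Phi(L)=\Omega$ of the three variations of $L$ in \eqref{defr}. The variation $z\,dL/dz$ multiplies each class by its degree. The variation $L\mu$ applies $\mu$ to the insertions. Since $\mu1=-2$, it also translates $\Omega$ by $2z$, which contributes the factor $2(2g-2+n)$. By Lemma \ref{shift} and the divisor equation, $[U,L]/z$ multiplies the part of curve class $\beta$ by $c_1(X)\cdot\beta$.

If $\mu x_i=\mu_ix_i$, the part of curve class $\beta$ has degree $\sum\mu_i+2(2g-2+n)-c_1(X)\cdot\beta$. So the total variation is zero, that is, $\Phi((1+\varepsilon r)L)=\Phi(L)$. Acting by $L^{-1}$ gives $r\in\fs$.
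\end{proof}

Call an equivariant endomorphism of $H$ \emph{block diagonal} if it preserves each local factor. It then acts by scalars on $V$ and on the factors $\kk$, and preserves the hyperbolic plane $\langle e,p\rangle$. Define
\[
E_+=\eta(p,\cdot)\,p,\qquad E_-=\eta(e,\cdot)\,e,\qquad\text{so that}\quad[\nu,E_\pm]=\pm2E_\pm .
\]
The skew block diagonal operators are the multiples of $\nu$. The symmetric ones are spanned by $E_+$, $E_-$, and operators that are scalar on $\langle e,p\rangle$. By Lemma \ref{ring}, $U$ is a multiple of $E_+$ plus an operator commuting with all block diagonal ones.

Evaluating the graph sum on $\Mb_{1,1}$, with $L=1+L_1z+\cdots$, gives
\begin{equation}\label{genusone}
\int_{\Mb_{1,1}}\Phi(L)_{1,1}(x)=\frac1{24}\tr\big((L_1x-x\star L_11)\star{}\big)-\frac12\tr\big((x\star{})L_1\big).
\end{equation}

\begin{lemm}\label{stab}
Every $r\in\fs$ is block diagonal. Moreover $r_1$ has no $E_-$ component, and $\tr(Ur_1)=0$.
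\end{lemm}
\begin{proof}
For $k\geq1$, the operator $r_k$ is block diagonal by \eqref{mixed}. The map $1+\varepsilon r_0$ is an isomorphism from $(H,\star)$ to the algebra with product $x\star y\star(1+\varepsilon r_01)^{-1}$. These algebras have the same local factors as subspaces, so $r_0$ is block diagonal too.

For $v\in V$, the element $r_1z$ changes $\int\omega_{0,4}(v,v,v,v)$ by $-3\eta(r_1p,p)\eta(v,v)^2$, because only the three boundary points contribute. So $\eta(r_1p,p)=0$, which means that $r_1$ has no $E_-$ component. Hence $[U,r_1]=0$. The last assertion now follows from \eqref{genusone} with $x=c_1(X)$ and $L=1+\varepsilon r_1z$.
\end{proof}

\begin{lemm}\label{aone}
The series \eqref{defr} has constant term $r_0=-\nu$.
\end{lemm}
\begin{proof}
By Lemma \ref{stab}, $r_0=-a\nu$ for some $a\in\kk$. The first two coefficients of \eqref{defr} give
\[
[U,L_1]=\mu-a\nu,\qquad L_1-L_1\mu+[U,L_2]=r_1-a\nu L_1 .
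\]
The operators $U$ and $L_1$ are symmetric. So for a skew operator $y$ we have
\[
\tr(UL_1y)=-\tr(UyL_1)=\tfrac12\tr([U,L_1]y).
\]
Multiply the second equation by $U$ and take the trace. Using $\tr(Ur_1)=0$ and $\tr\nu^2=2$, we get
\[
\tr(UL_1)=\tfrac12\tr\big((\mu-a\nu)(\mu+a\nu)\big)=\tfrac12\tr\mu^2-a^2.
\]
Let $\chi=\dim H$. We have $\tr((\mu1)\star{})=-2\chi$ and $\tr((\nu1)\star{})=-24$. So \eqref{genusone} gives
\[
\int\Omega_{1,1}(c_1(X))=\frac\chi{12}-\frac14\tr\mu^2-a+\frac{a^2}2 .
\]
Only constant maps contribute to the left side, which therefore equals $-\frac1{24}\int_Xc_1c_3$. The Libgober--Wood identity \cite{LW} for $X$ reads
\[
\sum_{i,j}h^{i,j}(i-2)^2=\frac\chi3+\frac16\int_Xc_1c_3 .
\]
The only off-diagonal Hodge numbers are $h^{3,1}=h^{1,3}=1$, so the sum is $\tr\mu^2+2$. Comparing the two formulae gives $(a-1)^2=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
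If $y$ is block diagonal and $[\nu,y]=my$, give $yz^k$ the \emph{weight} $k+\frac34m$. Then $E_+/z$ has weight $\frac12$. So bracketing a block diagonal series with $U/z$ raises weights. If $yz^k\neq0$ is infinitesimally symplectic and $k\geq1$, then
\begin{equation}\label{nonres}
k+m\neq0,
\end{equation}
because $m\in\{0,\pm2\}$, and $m=-2$ forces $k$ to be odd.

Take $L$ from Proposition \ref{special}. By Lemmas \ref{homog} and \ref{aone}, the series \eqref{defr} is $r=-\nu+\rho$, where $\nu,\rho\in\fs$ and $\rho(0)=0$. Since $\nu\in\fs$, the algebra $\fs$ is graded by both $k$ and $m$. By Lemma \ref{stab}, its homogeneous elements with $k\ge1$ have weight at least $1$.

Suppose $\rho\neq0$, and let $\sum\rho_{k,m}$ be its part of lowest weight $w$. Put
\[
x=-\sum\frac{\rho_{k,m}}{k+m}\in\fs,\qquad\gamma=\exp x .
\]
Then $\Phi(\gamma L)=\Phi(L)=\Omega$, so the lemmas above also apply to $\gamma L$. The series \eqref{defr} for $\gamma L$ is
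\[
z\frac{d\gamma}{dz}\gamma^{-1}+\gamma r\gamma^{-1}+\frac{U-\gamma U\gamma^{-1}}z\ =\ -\nu+\rho+z\frac{dx}{dz}+[\nu,x]+(\text{terms of weight}>w).
\]
By the choice of $x$, the part of weight $w$ cancels. Each such step raises the lowest weight by at least $\frac12$, so the process converges $z$-adically. In the limit we have $\Omega=\Phi(L)$ and $r=-\nu$. For $R=L^{-1}$ the latter equation is
\[
z\frac{dR}{dz}+\mu R-R\nu+\frac{[U,R]}z=0,
\]
which is \eqref{rec}. The equality $\Omega=\Phi(L)$ is \eqref{formula}.

For uniqueness, let $\tilde R$ be another equivariant symplectic solution, and put $x=\log(R^{-1}\tilde R)$. Then $x(0)=0$ and
\[
z\frac{dx}{dz}+[\nu,x]+\frac{[U,x]}z=0 .
\]
The local factors belong to distinct eigenvalues of $U$, and $\nu$ preserves them. So the off-diagonal blocks of $x$ vanish, by induction on the power of $z$. The components of $x$ of lowest weight then satisfy $(k+m)x_{k,m}=0$. By \eqref{nonres} we get $x=0$.\qed

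\subsection{The cubic fourfold}
We compare the formula with two invariants that were not used in its proof. From \eqref{cubic} we find
\[
p=\frac{h^4-6qh}3,\qquad e=e_0=\frac{21q-h^3}{27q},\qquad Ue=-\frac p{3q},\qquad \mu p=\frac43p+\frac29h^{\star4}.
\]
The case $k=0$ of \eqref{rec} then gives
\[
R_1p\equiv q\,e-\frac2{27}h^{\star3}\mod\kk p .
\]

\begin{exam}
For $v\in V$, formula \eqref{formula} gives
\[
\int\Omega_{0,4}(v,v,v,v)=3\eta(R_1p,p)\,\eta(v,v)^2=3q\,\eta(v,v)^2.
\]
This is the Fujiki relation on the variety of lines of $X$ \cite{BD}.
\end{exam}

\begin{exam}
By \eqref{genusone}, $\int\Omega_{1,1}(p)=\frac1{24}(-24q+6q)+\frac q2=-\frac q4$. We have $p=[\mathrm{pt}]-2qh$ and $\int\Omega_{1,1}(h)=-\frac14$. So the genus $1$, degree $1$ invariant with one point insertion is $-\frac34$.

To compute it directly, let $\Sigma$ be the universal line over the curve of lines through a general point. This is the resolution of a cone of degree $6$. Let $N$ be the bundle on $\Sigma$ formed by the normal bundles of the lines, and $\theta$ the first Chern class of the relative tangent bundle. Then $h^2=h\theta=6$ and $\theta^2=0$ on $\Sigma$. The maps in question are lines with a contracted elliptic tail, and they contribute
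\[
-\frac1{24}\int_\Sigma c_2(N)=-\frac1{24}\int_\Sigma(6h^2-3h\theta+\theta^2)=-\frac34 .
\]
\end{exam}

\end{document}
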